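\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\cU}{\mathcal U}
\newcommand{\bz}{\mathbf 0}
\newcommand{\bp}{\mathbf p}

\title{Milnor Fibers and Topological Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine to what extent the Milnor fiber of a reduced hypersurface singularity depends only on the ambient topological type. The Betti numbers and the rational monodromy are always topological invariants. The homotopy type is a topological invariant in at most five variables. In six or more variables it is not, contrary to a widely quoted statement: neither the integral homology nor the fundamental group of the Milnor fiber is an invariant. The positive results rest on a criterion for two singular hypersurfaces to be transverse, in terms of the Euler characteristics of nearby Milnor fibers.
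\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{traces}, Massey showed that the integral cohomology of the Milnor fiber of a non-isolated hypersurface singularity is computed by the complex of L\^e modules. From this he obtained bounds on the torsion and restrictions on the monodromy. One reason for wanting such information is that it is supposed to depend only on the topology of the hypersurface. The L\^e numbers themselves do not \cite{bobgaff}, and, by a recent preprint, neither does the multiplicity \cite{mult}.

The statement that reduced germs with the same ambient topological type have homotopy-equivalent Milnor fibers goes back to work of L\^e and Teissier in 1973 \cite{le}, \cite{teissier}. It is commonly quoted for all reduced germs; see, for instance, the introductory chapter of \cite{lecycles}. The argument is that the Milnor fiber is the infinite cyclic cover of the complement defined by the total linking number. This is correct for irreducible germs. However, a homeomorphism may preserve the linking numbers with some components and reverse those with the others, and it then fails to preserve the cover.

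We determine what happens in that case. In Section~\ref{sec:transverse}, we prove that two germs $f_1$ and $f_2$ have no common limiting tangent hyperplane if and only if the Milnor fiber of $f_1f_2$ has Euler characteristic zero at all nearby common zeroes. As in \cite{traces}, numerical data at nearby points is turned into a structural statement at the origin.

In Section~\ref{sec:invariance}, we deduce that a homeomorphism can mix signs only when the two groups of components are transverse in this sense. It follows that \emph{the rational homology of the Milnor fiber, with its monodromy, is a topological invariant of every reduced germ}, and that \emph{the homotopy type of the Milnor fiber is a topological invariant in at most five variables}.

In Section~\ref{sec:examples}, we show that both results are sharp. \emph{In six or more variables, there are reduced polynomials with the same ambient topological type whose Milnor fibers have different integral homology and different fundamental groups.} In particular, the theorem of King, Perron and Saeki \cite{king}, \cite{perron}, \cite{saeki}, that the topology of an isolated hypersurface singularity determines its defining function up to homeomorphisms of the source and target, does not extend to non-isolated singularities.

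\section{Review of Complements and Conormal Spaces}\label{sec:review}

Throughout, $f$ is a non-zero analytic function on a small neighborhood $\cU$ of the origin in $\C^{n+1}$, with $f(\bz)=0$ and with no critical points outside its zero set $V(f)$. For $\bp\in V(f)$, we write $F_{f,\bp}$ for the Milnor fiber at $\bp$, and $M_{f,\bp}$ for the complement of $V(f)$ in a small ball centered at $\bp$. Shrinking the ball induces a homotopy equivalence.

A class in $H^1(M_{f,\bp};\Z)$ defines a $\Z$-cover of $M_{f,\bp}$. Let $\theta_f$ be the class of the map $f/|f|$ to the circle. By Milnor's fibration theorem \cite{milnor}, the cover defined by $\theta_f$ is homotopy-equivalent to $F_{f,\bp}$, and the deck transformation corresponds to the monodromy. Thus, for a field $K$, the homology $H_*(F_{f,\bp};K)$ is a module over $K[t^{\pm1}]$. By the Monodromy Theorem, the complex eigenvalues of $t$ are roots of unity.

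Two germs $f$ and $g$ have the same \emph{ambient topological type} if there is a germ of a homeomorphism $\varphi:(\C^{n+1},V(f),\bz)\to(\C^{n+1},V(g),\bz)$. By comparing nested balls, one sees that $\varphi$ induces homotopy equivalences $M_{f,\bp}\simeq M_{g,\varphi(\bp)}$.

The \emph{relative conormal space} $C_f$ is the closure, in $\cU\times(\C^{n+1})^*$, of
\[
\{(x,c\,d_xf)\mid f(x)\neq0,\ c\in\C\}.
\]
It is analytic of pure dimension $n+2$, and its fibers $C_{f,x}$ are cones. A stratification in which $V(f)$ is a union of strata satisfies the $a_f$ condition if, for every stratum $S\subseteq V(f)$ and every $x\in S$, the covectors in $C_{f,x}$ vanish on $T_xS$. Given finitely many analytic sets and finitely many functions, there is a complex analytic Whitney stratification which is compatible with the sets and satisfies this condition for each of the functions \cite{hironaka}.

We need two lemmas, both variants of known results.

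\begin{lem}\label{lem:slice}
Let $h=(h_1,\dots,h_k)$ be analytic near the origin of $\C^m$, and suppose that $h$ is a submersion on $M=\{h_1\cdots h_k\neq0\}$. Let $C$ be the set of limits of linear combinations of the $d_xh_i$, as $x\in M$ tends to $\bz$. Let $P$ be a linear subspace on which no non-zero element of $C$ vanishes. Then, for small balls $B_r$ centered at $\bz$, the inclusion $M\cap P\cap B_r\to M\cap B_r$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Let $\pi:\C^m\to\C^m/P$ be the projection. For $x\in M$ near $\bz$, the restriction of $\pi$ to $\ker d_xh$ is onto, and its right inverse $\sigma_x$ of least norm is bounded by a constant $c$. Otherwise, there would be unit covectors vanishing on $P$ whose restrictions to $\ker d_{x_j}h$ tend to zero, with $x_j\to\bz$. A limit of these would belong to $C$.

For $x_0\in M\cap B_r$, solve $\dot x=-\sigma_x(\pi(x_0))$, starting at $x_0$, for time $1$. The map $h$ is constant along the solution, which therefore stays in $M$. This deforms $M\cap B_r$ into $P$, inside $M\cap B_{(c+1)r}$, and fixes the points of $P$. Since changing the radius induces homotopy equivalences for both $M$ and $M\cap P$, the lemma follows.
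\end{proof}

\begin{lem}\label{lem:euler}
Suppose that $n\geq1$, that $f=f_1f_2$, and that $f_1(\bp)=f_2(\bp)=0$. There are finitely many triples of integers $(a_i,b_i,e_i)$, with $a_i,b_i>0$, which have the following property. If $k,l\in\Z$ and $ka_i+lb_i\neq0$ for all $i$, then the cover of $M_{f,\bp}$ defined by $k\theta_{f_1}+l\theta_{f_2}$ has finite-dimensional rational homology, and its Euler characteristic is
\[
\sum_i e_i\,|ka_i+lb_i|.
\]
\end{lem}

\begin{proof}
Take an embedded resolution of $V(f)$ in which the preimage of $\bp$ is a divisor $E=\bigcup E_i$. Let $a_i$ and $b_i$ be the orders of $f_1$ and $f_2$ along $E_i$. Let $e_i=\chi(E_i^\circ)$, where $E_i^\circ$ consists of the points of $E_i$ which lie on no other component of the total transform.

Put $\Lambda=\Q[t^{\pm1}]$. The cover defines a local system $\mathcal L$ of free $\Lambda$-modules of rank one. If $j$ is the inclusion of the complement into the resolution, then $H^*(M_{f,\bp};\mathcal L)=\mathbb H^*(E;Rj_*\mathcal L)$. The stalk of $Rj_*\mathcal L$ at a point of $E$ is a Koszul complex on elements $t^m-1$ of $\Lambda$, one for each component through the point, and $m=ka_i+lb_i\neq0$ for the component $E_i$. Hence the stalk cohomology is finite-dimensional over $\Q$. Its Euler characteristic is $-|ka_i+lb_i|$ on $E_i^\circ$. At the other points of $E$ it is zero, because there the stalk is the cone of an endomorphism of a complex with finite-dimensional cohomology.

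Thus $H^*(M_{f,\bp};\mathcal L)$ is finite-dimensional, with Euler characteristic $-\sum e_i|ka_i+lb_i|$. By the Universal Coefficient Theorem over $\Lambda$, its dimension in degree $d+1$ is the $d$-th Betti number of the cover.
\end{proof}

\begin{rem}
For one function and a generic hyperplane, Lemma~\ref{lem:slice} is the case of L\^e's attaching theorem \cite{leattach} in which the polar curve is empty. Lemma~\ref{lem:euler} is a form of Sabbah's extension \cite{sabbah} of A'Campo's formula \cite{acampzeta} to several functions.
\end{rem}

\section{Transverse Factors}\label{sec:transverse}

In this section, $f=f_1f_2$, where $f_1$ and $f_2$ vanish at the origin and have no common factor.

\begin{defn}
We say that $f_1$ and $f_2$ are \emph{transverse at $x$} if $C_{f_1,x}\cap C_{f_2,x}=\{0\}$. We write $Z(f_1,f_2)$ for the set of points at which they are not transverse.
\end{defn}

The set $Z(f_1,f_2)$ is the image of $\mathbb P(C_{f_1})\cap\mathbb P(C_{f_2})$ under a proper map, and so it is closed and analytic. Functions of disjoint sets of variables are transverse everywhere.

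\begin{thm}\label{thm:transverse}
The following are equivalent:

\smallskip
\noindent a) $f_1$ and $f_2$ are transverse at the origin;

\smallskip
\noindent b) $\chi(F_{f,\bp})=0$ for all $\bp\in V(f_1,f_2)$ in a neighborhood of the origin.

\smallskip
When these conditions hold, the diagonal map $M_{f,\bz}\to M_{f_1,\bz}\times M_{f_2,\bz}$ is a homotopy equivalence, and $F_{f,\bz}$ is homotopy-equivalent to the mapping torus of
\[
h_1\times h_2^{-1}:F_{f_1,\bz}\times F_{f_2,\bz}\to F_{f_1,\bz}\times F_{f_2,\bz},
\]
where $h_i$ is the geometric monodromy of $f_i$.
\end{thm}

\begin{proof}
Assume a). Apply Lemma~\ref{lem:slice} to the map $(x,y)\mapsto(f_1(x),f_2(y))$, with $P$ the diagonal. Here $C=C_{f_1,\bz}\times C_{f_2,\bz}$, and $(\xi_1,\xi_2)$ vanishes on $P$ only if $\xi_1=-\xi_2$. This gives the first homotopy equivalence.

The $\Z^2$-cover of the product defined by $\theta_{f_1}$ and $\theta_{f_2}$ is homotopy-equivalent to $F_{f_1,\bz}\times F_{f_2,\bz}$. The cover defined by $\theta_f=\theta_{f_1}+\theta_{f_2}$ is its quotient by the deck transformation $(1,-1)$. This gives the second equivalence. A mapping torus has Euler characteristic zero, and transversality is an open condition, so b) follows.

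Now assume b), and suppose that $\bz\in Z:=Z(f_1,f_2)$. We obtain a contradiction in four steps.

\smallskip
\noindent\emph{Step 1: we may assume that $Z\cap V(f_1,f_2)=\{\bz\}$.}

Let $T=Z\cap V(f_1,f_2)$. Choose a Whitney stratification which is compatible with $V(f_1)$, $V(f_2)$ and $T$, and which satisfies the $a_{f_1}$, $a_{f_2}$ and $a_f$ conditions. Choose a point $\bp$ near $\bz$ in a stratum $S$ which is open in $T$. Let $N$ be an affine subspace through $\bp$ complementary to $T_\bp S$. Near $\bp$, the subspace $N$ is transverse to all strata, and $N\cap T=\{\bp\}$. By Lemma~\ref{lem:slice}, the Milnor fiber of $f|_N$ at $\bp$ has Euler characteristic zero.

We claim that, for $x\in N$ near $\bp$, the cone $C_{f_i|_N,x}$ is the image of $C_{f_i,x}$ under restriction of covectors. Let $D$ be the part of $C_{f_i}$ lying over $N$. Every component of $D$ has dimension at least $\dim N+1$. The part of $D$ over $V(f_i)$ lies in the union of the conormal bundles of the strata, restricted to $N$, and this union has dimension $\dim N$. Hence $D$ is the closure of its part over $N-V(f_i)$. Near $\bp$, restriction kills no non-zero covector of $D$, so it is a proper map on $D$. The claim follows.

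If $x\in N\cap V(f_1,f_2)$, then $C_{f_1,x}$ and $C_{f_2,x}$ lie in the conormal space of the same stratum, and restriction to $N$ is injective on that space. Thus $f_1|_N$ and $f_2|_N$ are transverse at $x$ exactly when $x\neq\bp$.

We replace $(\cU,\bz)$ by $(N,\bp)$, and again choose a stratification as above. From b), we now use only that $\chi(F_{f,\bz})=0$.

\smallskip
\noindent\emph{Step 2: $Z\cap V(f)=\{\bz\}$ near the origin.}

Let $\rho(x)=|x|^2$. For small $x\neq\bz$ in a stratum $S$, the form $d\rho$ is non-zero on $T_xS$. We have the following stratified version of a lemma of Milnor.

\smallskip
\noindent$(*)$ If $x\in S$ is small and $f_i(x)\neq0$, then $d\arg f_i$ and $d\rho$ are linearly independent on $T_xS$.
\smallskip

If not, the Curve Selection Lemma gives a real analytic arc $\gamma(u)$, of order $m\geq 1$ at $u=0$, which lies in $S-V(f_i)$ for $u>0$, and along which $d\arg f_i=c(u)\,d\rho$ on $TS$. On the vector $\gamma'$, the form $d\arg f_i$ is bounded, while $d\rho$ has order exactly $2m-1$. Hence $c(u)=O(u^{1-2m})$. On the vector $\sqrt{-1}\,\gamma'$, the form $d\rho$ is $O(u^{2m})$, so $d\arg f_i$ is $O(u)$. But this last value is the derivative of $\log|f_i(\gamma(u))|$, which is unbounded. This proves $(*)$.

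Suppose that $x\in Z$ and $f_2(x)=0\neq f_1(x)$. Then $d_xf_1\in C_{f_2,x}$, so $d_xf_1$ vanishes on the stratum through $x$. This contradicts $(*)$. The same argument applies with the indices exchanged.

\smallskip
\noindent\emph{Step 3: the origin is not an isolated point of $Z$.}

Suppose that $Z$ meets a small closed ball $B$ only at $\bz$. Let $\alpha$ be an affine automorphism of $\C^{n+1}$ close to the identity, and put $Z_\alpha=Z(f_1,f_2\circ\alpha)$. By compactness, $Z_\alpha$ misses $\partial B$. Thus $Z_\alpha\cap B$ is a compact analytic subset of the open ball, and is finite.

Choose a non-zero $\xi\in C_{f_1,\bz}\cap C_{f_2,\bz}$. There are points $x_i\notin V(f_i)$, arbitrarily close to $\bz$, at which the line spanned by $d_{x_i}f_i$ is arbitrarily close to the line spanned by $\xi$. Hence we can choose $\alpha$, as close to the identity as we wish, so that $\alpha(x_1)=x_2$ and so that $df_1$ and $d(f_2\circ\alpha)$ are proportional at $x_1$. Near $x_1$, the set $Z_\alpha$ is the locus where two nowhere-zero $1$-forms are proportional. It is defined by $n$ equations in $\C^{n+1}$, and so it has positive dimension at $x_1$. This is a contradiction.

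\smallskip
\noindent\emph{Step 4: $\chi(F_{f,\bz})\neq0$.}

Let $F=B\cap f^{-1}(\delta)$ be the Milnor fiber. We claim that, for small $\delta\neq0$, the map $\arg f_1:F\to S^1$ restricts to a submersion on $\partial F$.

If not, there are points $x_j\in\partial B-V(f)$, converging to a point $x\in V(f)$, such that $d\arg f_1$ and $d\rho$ are dependent on $\ker d_{x_j}f$. Let $S$ be the stratum through $x$. If $f_1(x)\neq0$, then the $a_f$ condition makes these forms dependent on $T_xS$, contrary to $(*)$. If $f_2(x)\neq0$, the same argument applies, since $d\arg f_1=-d\arg f_2$ on $\ker df$.

Suppose that $f_1(x)=f_2(x)=0$. At $x_j$, the complex covectors $df_1$, $df_2$ and $\partial\rho$ are linearly dependent. After scaling and passing to a subsequence, the first two converge to non-zero covectors $\xi_i\in C_{f_i,x}$. These are independent, because $x\notin Z$. They both vanish on $T_xS$, while $\partial\rho$ does not. So the three limits are independent. This contradiction proves the claim.

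The critical points of $f_1|_F$ are the points of $Z\cap F$. None lies on $\partial F$, so there are finitely many. There is at least one, because, by Steps 2 and 3, $Z$ contains a curve through $\bz$ on which $f$ is not constant.

By the claim, there is a gradient-like vector field for $\arg f_1$ on $F$ which is tangent to $\partial F$ and has no zero there. Its index at $x\in Z\cap F$ is $(-1)^n\mu_x$, where $\mu_x\geq1$ is the Milnor number of $f_1|_F$ at $x$. The Poincar\'e--Hopf Theorem gives
\[
(-1)^n\chi(F)=\sum_{x\in Z\cap F}\mu_x>0,
\]
which is the desired contradiction.
\end{proof}

\begin{rem}
The nearby points in b) cannot be omitted. The Milnor fiber of $x(y^2+xz)$ at the origin is homotopy-equivalent to a circle, but the two factors are not transverse. At the other points of the $z$-axis, the Milnor fiber has Euler characteristic $-2$.

Theorem~\ref{thm:transverse} is an analog, for arbitrary germs, of Crapo's theorem \cite{crapo} that an essential central hyperplane arrangement is a product exactly when its projective complement has Euler characteristic zero. It is also close in spirit to the study of morphisms without slopes \cite{maisonobe}.
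\end{rem}

\section{Topological Invariance}\label{sec:invariance}

We can now describe all the ways in which two Milnor fibers can differ within one topological type.

\begin{thm}\label{thm:structure}
Let $f$ and $g$ be reduced germs with the same ambient topological type. Then at least one of the following holds.

\smallskip
\noindent i) There is a homotopy equivalence $M_{f,\bz}\simeq M_{g,\bz}$ under which $\theta_g$ corresponds to $\pm\theta_f$. In particular, $F_{f,\bz}\simeq F_{g,\bz}$.

\smallskip
\noindent ii) There is a factorization $f=f_1f_2$ into non-units which are transverse at the origin, and there are homotopy equivalences
\[
M_{f,\bz}\simeq M_{f_1,\bz}\times M_{f_2,\bz}\simeq M_{g,\bz}
\]
under which $\theta_f=\theta_{f_1}+\theta_{f_2}$ and $\theta_g=\theta_{f_1}-\theta_{f_2}$. In particular, $F_{f,\bz}$ and $F_{g,\bz}$ are homotopy-equivalent to the mapping tori of $h_1\times h_2^{-1}$ and $h_1\times h_2$, respectively.
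\end{thm}

\begin{proof}
Let $\varphi$ be the homeomorphism. The smooth points of $V(f)$ which $\varphi$ maps to smooth points of $V(g)$ are dense in $V(f)$. At such a point, both local complements are homotopy circles, so $\varphi$ takes a meridian to a meridian or its inverse. The meridians of the irreducible components form bases of $H_1(M_{f,\bz};\Z)$ and $H_1(M_{g,\bz};\Z)$. Therefore $\varphi_*$ is a signed permutation of these bases, and, by density, $\varphi$ permutes the components accordingly.

Write $f=f_1f_2$, where $f_1$ defines the components with sign $+$ and $f_2$ defines those with sign $-$. Let $g=g_1g_2$ be the corresponding factorization. Then
\[
\varphi^*\theta_{g_1}=\theta_{f_1}\qquad\text{and}\qquad\varphi^*\theta_{g_2}=-\theta_{f_2}.
\]
If $f_1$ or $f_2$ is a unit, then i) holds.

Otherwise, let $\bp\in V(f_1,f_2)$ be near the origin. The two equalities remain true on $M_{f,\bp}$. So the cover of $M_{f,\bp}$ defined by $k\theta_{f_1}+l\theta_{f_2}$ is homotopy-equivalent to the cover of $M_{g,\varphi(\bp)}$ defined by $k\theta_{g_1}-l\theta_{g_2}$. Applying Lemma~\ref{lem:euler} to both, we find that
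\[
\sum_ie_i\,(ka_i+lb_i)=\sum_je'_j\,|ka'_j-lb'_j|
\]
for all pairs of positive integers $(k,l)$ outside finitely many lines. By homogeneity and continuity, this holds for all positive real $k$ and $l$.

Collect the terms on the right into a sum $\sum_r c_r|k-rl|$ over distinct positive ratios $r$. The left side is linear, and so differentiability along the line $k=rl$ forces $c_r=0$. Hence both sides vanish identically. Taking $k=l=1$ gives $\chi(F_{f,\bp})=0$. Now ii) follows from Theorem~\ref{thm:transverse}.
\end{proof}

Let $K$ be a field, and let $\Lambda=K[t^{\pm1}]$. For a $\Lambda$-module $A$, let $\overline A$ denote $A$ with the action of $t$ inverted. In case ii), the chain complex of the cover defined by $\theta_{f_1}+\theta_{f_2}$ is the tensor product, over $\Lambda$, of the chain complexes of the covers defined by $\theta_{f_1}$ and $\theta_{f_2}$. Put $A_i=H_i(F_{f_1,\bz};K)$ and $A'_j=H_j(F_{f_2,\bz};K)$. As $\Lambda$ is a P.I.D., the K\"unneth formula gives isomorphisms of $\Lambda$-modules
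\[
H_d(F_{f,\bz};K)\cong\bigoplus_{i+j=d}A_i\otimes_\Lambda A'_j\ \oplus\bigoplus_{i+j=d-1}\operatorname{Tor}^\Lambda_1(A_i,A'_j).\tag{$\dagger$}
\]
The same formula holds for $g$, with $A'_j$ replaced by $\overline{A'_j}$.

\begin{cor}\label{cor:rational}
Let $f$ and $g$ be reduced germs with the same ambient topological type. Then, for all $d$, there is an isomorphism $H_d(F_{f,\bz};\Q)\cong H_d(F_{g,\bz};\Q)$ which commutes with the monodromies. In particular, the Betti numbers of the Milnor fiber, and the characteristic polynomials and Jordan forms of the monodromy, are topological invariants.
\end{cor}

\begin{proof}
By the Monodromy Theorem, each rational homology group $A$ of a Milnor fiber is a direct sum of modules $\Q[t^{\pm1}]/(\Phi^k)$, with $\Phi$ cyclotomic. Cyclotomic polynomials are reciprocal up to sign, so $A\cong\overline A$. This settles case i) of Theorem~\ref{thm:structure}, and, together with $(\dagger)$, it settles case ii).
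\end{proof}

\begin{cor}\label{cor:five}
Let $f$ and $g$ be reduced germs with the same ambient topological type. Suppose that $n+1\leq5$, or that $\chi(F_{f,\bz})\neq0$. Then case i) of Theorem~\ref{thm:structure} holds. Thus the Milnor fibers are homotopy-equivalent, and the monodromies correspond up to inversion.
\end{cor}

\begin{proof}
Suppose that ii) holds. Then $\chi(F_{f,\bz})=0$, so $n+1\leq5$. The cones $C_{f_1,\bz}$ and $C_{f_2,\bz}$ meet only at $0$, so their dimensions add up to at most $5$. Choose $i$ with $\dim C_{f_i,\bz}\leq2$. No non-zero element of this cone vanishes on a generic $2$-plane $P$. By Lemma~\ref{lem:slice}, the pair $(M_{f_i,\bz},\theta_{f_i})$ is homotopy-equivalent to the corresponding pair for the plane curve germ $f_i|_P$.

Every plane curve germ is equisingular to one all of whose branches are real; see \cite{acampcurves}. For such a curve, complex conjugation negates the class of every meridian. Hence $M_{f_i,\bz}$ has a self-equivalence which negates $\theta_{f_i}$. Applying it to the $i$-th factor in ii) takes $\theta_{f_1}-\theta_{f_2}$ to $\pm(\theta_{f_1}+\theta_{f_2})$.
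\end{proof}

\section{Examples}\label{sec:examples}

The symmetry $A\cong\overline A$ can fail in positive characteristic. We use this, in two examples, to prove the following.

\begin{thm}\label{thm:counter}
For every $n+1\geq6$, there are reduced weighted homogeneous polynomials $f$ and $g$ on $\C^{n+1}$ such that a real-linear isometry takes $V(f)$ to $V(g)$, but
\[
\dim H_2(F_{f,\bz};\Z/2\Z)>\dim H_2(F_{g,\bz};\Z/2\Z),
\]
and $\pi_1(F_{f,\bz})$ is not isomorphic to $\pi_1(F_{g,\bz})$.
\end{thm}

\begin{exm}\label{exm:surface}
Let $K$ be the field with $8$ elements, and let $\xi$ generate the group $K^*$, which has order $7$. We construct a reduced weighted homogeneous polynomial
\[
q=y^3+a(x_0,x_1)\,y+b(x_0,x_1)
\]
such that \emph{exactly one of $\xi$ and $\xi^{-1}$ is an eigenvalue of the monodromy on $H_1(F_{q,\bz};K)$.}

\smallskip
\noindent\emph{The Burau local system.}
Let $\mathcal D=\{(a,b)\in\C^2\mid 4a^3+27b^2\neq0\}$. Its fundamental group is the braid group on three strands. For $\eta\in K^*-\{1\}$, let $K_\eta$ be the pull-back, by the function $y^3+ay+b$, of the rank one local system on $\C^*$ with monodromy $\eta$. For $(a,b)\in\mathcal D$, the homology with coefficients in $K_\eta$ of the complement of the three roots is $2$-dimensional, and is concentrated in degree $1$. These groups form a local system $\V_\eta$ on $\mathcal D$. It is the reduced Burau representation, evaluated at $\eta$; see \cite[Chapter 3]{kassel}. We use three standard facts, in which the signs depend on conventions and do not matter.

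\begin{itemize}
\item The full twist, which is the loop $(e^{2iu}a,e^{3iu}b)$ for $0\leq u\leq2\pi$, acts by the scalar $\eta^{\pm3}$.
\item A standard generator of the braid group has eigenvalues $1$ and $-\eta^{\pm1}=\eta^{\pm1}$.
\item $\V_{\eta^{-1}}$ is dual to $\V_\eta$. This is Poincar\'e duality, which applies because the monodromies $\eta$ and $\eta^3$, around the roots and around a large circle, are non-trivial.
\end{itemize}

\smallskip
\noindent\emph{A cover of genus zero.}
Let $j=4a^3/(4a^3+27b^2)$. Over $\C-\{0,1\}$, the fibers of $j$ are copies of $\C^*$, whose fundamental groups are generated by the full twist. Hence the $9$ lines in the stalks of $\V_\xi$ define a $9$-sheeted cover of $\C-\{0,1\}$. The braid group modulo the full twist is $PSL_2(\Z)$. In it, the loops around $j=0$ and $j=1$ have orders $3$ and $2$, and the loop around $j=\infty$ is conjugate to a standard generator or its inverse.

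In $PGL_2(K)$, the loop around $\infty$ has order $7$, and it permutes the $9$ lines in cycles of lengths $7,1,1$. The product of the three loops is trivial, so neither of the other two is trivial in $PGL_2(K)$. An involution in characteristic $2$ is unipotent, so its cycles have lengths $2,2,2,2,1$. An element of order $3$ fixes no line, since the stabilizer of a line has order $56$; its cycles have lengths $3,3,3$.

Every orbit of the monodromy group has size divisible by $3$, and one orbit has size at least $7$. So the cover is connected. Its compactification has Euler characteristic $-9+3+5+3=2$. Thus it is given by a rational function $J=A/Q$ on $\mathbb P^1$, where $A$ and $Q$ are coprime forms of degree $9$ in $x_0$ and $x_1$.

\smallskip
\noindent\emph{The polynomial.}
Put $R=Q-A$. Let $\ell_1,\dots,\ell_{11}$ be the distinct linear factors of $AQR$, and let $W=\C^2-V(\ell_1\cdots\ell_{11})$. For integers $m_i\geq0$, set
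\[
c=\prod_i\ell_i^{m_i},\qquad a=3ARc^2,\qquad b=2AR^2c^3.
\]
Then $4a^3+27b^2=108A^2R^3Qc^6$ and $j(a,b)=J$. So $q=y^3+ay+b$ is reduced, and it is weighted homogeneous for the weights $(1,1,9+\deg c)$.

Pull $\V_\eta$ back to $W$ by the map $(a,b)$. By the construction of $J$, the local system $\V_\xi$ on $W$ has a subsystem $\mathbb L$ of rank one. Increasing $m_i$ by $1$ multiplies the monodromy around $V(\ell_i)$ by $\xi^{\pm3}$, which generates $K^*$, and does not change the monodromy around the other lines. We can therefore choose the $m_i$ so that $\V_\xi/\mathbb L$ is trivial, and we do so. Then $H_0(W;\V_\xi)\neq0$.

One of the lines $V(\ell_i)$ corresponds to the unramified point of $J$ over $1$. Its meridian acts as a projective involution, and so $\mathbb L$ is the only subsystem of rank one. Another line corresponds to an unramified point over $\infty$. Its meridian has two distinct eigenvalues, and so $\mathbb L$ is not trivial. Thus $H^0(W;\V_\xi)=0$. By duality, $H_0(W;\V_{\xi^{-1}})=0$.

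\smallskip
\noindent\emph{The Milnor fiber.}
Let $M=\C^3-V(q)$, which is homotopy-equivalent to $M_{q,\bz}$. The part $M^\circ$ of $M$ lying over $W$ is a fiber bundle over $W$, and the Leray spectral sequence gives $H_1(M^\circ;K_\eta)\cong H_0(W;\V_\eta)$.

Removing the curve $V(x_0,x_1)$ from $M$ does not change $H_1$, since it has real codimension $4$. What remains of $M-M^\circ$ is a disjoint union of connected smooth surfaces $D_i\subseteq V(\ell_i)$. On each $D_i$, a large circle in the $y$-direction has monodromy $\eta^3\neq1$, so $H_0(D_i;K_\eta)=0$. By the Gysin sequence, $H_1(M;K_\eta)\cong H_1(M^\circ;K_\eta)$. Therefore
\[
H_1(M;K_\xi)\neq0\qquad\text{and}\qquad H_1(M;K_{\xi^{-1}})=0.
\]
Finally, $F_{q,\bz}$ is connected, because $q$ is reduced. So the Wang sequence identifies $H_1(M;K_\eta)$ with the cokernel of $t-\eta$ on $H_1(F_{q,\bz};K)$. This proves our assertion.
\end{exm}

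\begin{exm}\label{exm:product}
Let $q$ be as in Example~\ref{exm:surface}, and let $\bar q$ be obtained from $q$ by conjugating its coefficients. On $\C^3\times\C^3$, define
\[
f(z,w)=q(z)\,q(w)\qquad\text{and}\qquad g(z,w)=q(z)\,\bar q(w).
\]
Both are reduced and weighted homogeneous. The isometry $(z,w)\mapsto(z,\bar w)$ takes $V(f)$ to $V(g)$, and puts us in case ii) of Theorem~\ref{thm:structure}, with $f_1=q(z)$ and $f_2=q(w)$.

Apply $(\dagger)$ with $d=2$, over an algebraic closure $\Bbbk$ of $K$. Here $A_i=A'_i=H_i(F_{q,\bz};\Bbbk)$, and $A_0=\Lambda/(t-1)$. The terms which involve $A_0$ are kernels or cokernels of $t-1$, and so they have the same dimensions for $f$ and $g$. The only other term is $A_1\otimes_\Lambda A_1$ for $f$, and $A_1\otimes_\Lambda\overline{A_1}$ for $g$.

Let $\nu_k(\lambda)$ be the number of Jordan blocks of $t$ on $A_1$ with eigenvalue $\lambda$ and size at least $k$. The two tensor products have dimensions $\sum_{k,\lambda}\nu_k(\lambda)^2$ and $\sum_{k,\lambda}\nu_k(\lambda)\nu_k(\lambda^{-1})$. Hence
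\[
\dim H_2(F_{f,\bz};\Bbbk)-\dim H_2(F_{g,\bz};\Bbbk)=\frac12\sum_{k,\lambda}\big(\nu_k(\lambda)-\nu_k(\lambda^{-1})\big)^2.
\]
By Example~\ref{exm:surface}, the term with $k=1$ and $\lambda=\xi$ is positive. This proves the inequality in Theorem~\ref{thm:counter}.

Now repeat the calculation with $M_{q,\bz}$ replaced by the classifying space of its fundamental group. This does not change $A_0$ or $A_1$. The two covers of the product become classifying spaces for $\pi_1(F_{f,\bz})$ and $\pi_1(F_{g,\bz})$. So these groups have different second homology modulo $2$, and they are not isomorphic.

For $n+1>6$, regard $f$ and $g$ as functions of more variables. This does not change the homotopy types of the Milnor fibers, and completes the proof of Theorem~\ref{thm:counter}.
\end{exm}

\begin{rem}
The method of Example~\ref{exm:surface} is due to Degtyarev \cite{degtyarev}, who used genus zero subgroups of the modular group and the Burau representation to find the Alexander modules of trigonal curves. Non-reciprocal modules, including this one over the field with $8$ elements, appear in his work. We have given a proof because we also need the absence of the inverse eigenvalue for the surface germ. The device of conjugating one of two pieces is familiar from the square and granny knots, and from Rybnikov's arrangements \cite{rybnikov}. There, it changes the topology of the complement. Here, it preserves the hypersurface up to isometry and changes the Milnor fiber.
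\end{rem}

\begin{rem}
Homeomorphisms of the source and target preserve the homotopy type of the Milnor fiber. So the functions of Example~\ref{exm:product} are not topologically right-left equivalent. Their L\^e module complexes \cite{traces} are quasi-isomorphic over $\Q$, by Corollary~\ref{cor:rational}, but not over $\Z$. We do not know whether two \emph{irreducible} germs with the same ambient topological type are always topologically right-left equivalent.
\end{rem}

\end{document}
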